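\documentclass[11pt,fleqn]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{corollary}[theorem]{\bf Corollary}

\newcommand{\E}{\mathbb E}

\numberwithin{equation}{section}

\begin{document}
\title{{\Large On the size-Ramsey number of subcubic graphs}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The size-Ramsey number $\hat R(H,J)$ is the least number of edges in a graph all of whose red/blue edge colorings contain a red copy of $H$ or a blue copy of $J$. We write $\hat R(H)$ for $\hat R(H,H)$.

Paths and cycles have linear size-Ramsey numbers. R\"odl and Szemer\'edi showed that this does not extend to all graphs of maximum degree three, and conjectured that some such graphs on $n$ vertices satisfy $\hat R(H)\geq n^{1+c}$, for a constant $c>0$. The best lower bound so far, due to Tikhomirov, is $n\exp(c\sqrt{\log n})$.

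We construct $n$-vertex graphs $H$ of maximum degree three for which both $\hat R(H)$ and $\hat R(H,C_n)$ are at least $n^{1+c/\log\log n}$. The bound becomes $n^{1+\delta/10}$ if the maximum degree is allowed to be $(\log n)^{\delta}$, where $0<\delta\leq 1$ is fixed. We also show that subdividing every edge $o(\log n/\log\log n)$ times does not always make the size-Ramsey number of a bounded degree graph linear, whereas $O(\log n)$ subdivisions are known to suffice.
\\

\noindent{\small Keywords: Ramsey number, Size-Ramsey number, Bounded degree graphs, Random graphs, Subdivisions.}\\
{\small AMS subject classification: 05C55, 05D10, 05D40}
\end{abstract}

\section{Introduction}
Let $G$, $H$ and $J$ be graphs. The notation $G\longrightarrow (H,J)$ means that each coloring of the edges of $G$ with red and blue yields a red copy of $H$ or a blue copy of $J$. Such a graph $G$ always exists, by Ramsey's theorem. The least possible number of its edges is the {\it size-Ramsey number} $\hat R(H,J)$, a parameter which goes back to Erd\H{o}s, Faudree, Rousseau and Schelp \cite{EFRS}. We abbreviate $\hat R(H,H)$ to $\hat R(H)$.

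Several basic families of sparse graphs have size-Ramsey numbers linear in their order. This was proved for paths by Beck \cite{Be1}, for bounded degree trees by Friedman and Pippenger \cite{FP}, and for cycles by Haxell, Kohayakawa and \L{}uczak \cite{HKL}. Javadi, Khoeini, Omidi and Pokrovskiy \cite{JKOP} obtained explicit constants for cycles, with any number of colors. The dependence on the number of colors has since been determined up to a constant in the exponent for long odd cycles \cite{BDS}, and up to a constant factor for long even cycles \cite{WW}.

Much less is known once vertices of degree three are allowed. Call a graph {\it subcubic} if its maximum degree is at most three. Beck \cite{Be2} asked whether all bounded degree graphs have linear size-Ramsey numbers. R\"odl and Szemer\'edi \cite{RS} answered this in the negative with subcubic $n$-vertex graphs satisfying $\hat R(H)\geq cn(\log n)^{1/60}$. They conjectured that for each $\Delta\geq 3$ there is $c>0$ such that, for large $n$, the maximum of $\hat R(H)$ over $n$-vertex graphs of maximum degree at most $\Delta$ lies between $n^{1+c}$ and $n^{2-c}$.

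The upper bound in this conjecture was established by Kohayakawa, R\"odl, Schacht and Szemer\'edi \cite{KRSS} and has been sharpened several times, see \cite{CDMM,DP}. The lower bound is one of the main open problems on size-Ramsey numbers, see \cite{CDMM,Co}. Up to now the strongest result in its direction has been that of Tikhomirov \cite{Ti}, who found subcubic graphs with
$$\hat R(H)\geq cn\exp\big(c\sqrt{\log n}\big).$$
Our main result replaces $\sqrt{\log n}$ by $\log n/\log\log n$. It applies even when the graph required in the second color is only a cycle.

\begin{theorem}\label{Basic}
For every sufficiently large $n$, there is a subcubic graph $H$ on $n$ vertices such that
$$\min\big\{\hat R(H),\ \hat R(H,C_n)\big\}\geq n^{1+\frac{1-o(1)}{4\log\log n}}.$$
\end{theorem}

This falls short of the conjecture of R\"odl and Szemer\'edi, which remains open, by the factor $\log\log n$ in the exponent. Theorem~\ref{Basic} is a special case of Theorem~\ref{General}, which treats every maximum degree and every subdivision length (see also Corollaries~\ref{Polynomial} and~\ref{Subdivision}).

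We keep the general plan of \cite{RS,Ti}. The graph $H$ contains many independent random pieces. Since a ball in a graph of small degree has few possible shapes, each vertex of the host graph can serve only a few of these pieces. The edges meeting a vertex of large degree, or a vertex that serves the least popular piece, then receive one color, and all remaining edges receive the other. In \cite{Ti} the ball has to contain an entire piece. For a host of degree $d$ its radius is then of order $\log d$, which restricts $d$ to $\exp(O(\sqrt{\log n}))$.

The new ingredient is a graph of logarithmic degree for which balls of radius two are enough. Each piece is a chain of blocks of doubling sizes, with random edges between consecutive blocks. In any copy of the chain, the first block lies in the neighborhood of a single vertex, while no neighborhood is large enough to hold half of the last block. At the place where the change occurs, one ball of radius two carries a great deal of information about the random edges, and no ball can do this for many chains. This argument is given in Section~2. In Section~3 we reduce the degree to three and color the host graph.

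All logarithms denoted by $\log$ are to the base $2$, and $[m]=\{1,\ldots,m\}$. We write $\Delta(G)$ for the maximum degree of $G$, $N_G(x)$ for the set of neighbors of a vertex $x$, and $\tau(G)$ for the least size of a set of vertices meeting all edges of $G$.


\section{A layered graph versus graphs of small degree}
The aim of this section is to find a graph $F$ of logarithmic maximum degree whose copies in any graph of moderate degree can all be destroyed by deleting a tiny fraction of the vertices. We start with the construction and some definitions.

Fix an integer $h\geq 3$ and put
$$M=2^h,\qquad k=10h.$$
Let $T$ be the perfect binary tree of height $h$, so that $T$ has $M$ leaves. We refer to the vertices of $T$ as {\it nodes}, and denote the parent of a non-root node $a$ by $a^+$. Take pairwise disjoint sets $V_a$, one for each node $a$, where $|V_a|$ is the number of leaves in the subtree rooted at $a$. Thus $|V_a|=1$ when $a$ is a leaf, $|V_a|=M$ when $a$ is the root, and $|V_{a^+}|=2|V_a|$ for every non-root node $a$.

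For each non-root node $a$, define a random bipartite graph $F_a$ between $V_a$ and $V_{a^+}$ as follows. Every vertex of $V_{a^+}$ chooses $k$ vertices of $V_a$ uniformly at random, with repetition allowed, and is joined to each chosen vertex by a single edge. All choices, for all nodes and vertices, are independent. Let $F$ be the union of the graphs $F_a$. It has $(h+1)M$ vertices, and none of them is isolated. Graphs of this shape are known in the theory of routing as multibutterflies, or randomly wired splitter networks \cite{LM,Up}.

\begin{lemma}\label{Degree}
With probability at least $1-1/M$, we have $\Delta(F)\leq 100h$.
\end{lemma}
\begin{proof}
Let $u\in V_a$ and $s=|V_a|$. The choices made by $u$ give at most $2k$ edges, as $a$ has at most two children. Every other edge at $u$ arises from one of the $2ks$ choices defining $F_a$, each of which equals $u$ with probability $1/s$. The probability that at least $8k$ of them equal $u$ is at most
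$$\binom{2ks}{8k}s^{-8k}\leq \Big(\frac{e}{4}\Big)^{8k}\leq 2^{-k}=M^{-10}.$$
As $F$ has at most $M^2$ vertices, the union bound shows that all degrees are at most $10k=100h$ with the required probability.
\end{proof}

Next we describe what can be seen within two steps of a vertex in a graph of maximum degree $D$. For a positive integer $D$, a {\it $D$-pattern} is a sequence $L=(L_1,\ldots,L_D)$ of subsets of $[D^2]$, each of size at most $D$. Each $L_i$ can be recorded by a list of $D$ elements of $\{0,1,\ldots,D^2\}$, so
\begin{equation}\label{Count}
\text{the number of $D$-patterns is at most } (D^2+1)^{D^2}.
\end{equation}
We say that a non-root node $a$ {\it fits} $L$ if there are a set $A\subseteq V_a$ with $|A|\geq |V_a|/2$ and maps $f:A\to [D]$ and $g:V_{a^+}\to\{0,1,\ldots,D^2\}$ such that
\begin{itemize}
\item[(i)] $g(v)\in L_{f(u)}$ whenever $u\in A$, $v\in V_{a^+}$ and $uv$ is an edge of $F_a$;
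\item[(ii)] for each $u\in A$, at most half of the vertices $v\in V_{a^+}$ satisfy $g(v)\in L_{f(u)}$.
\end{itemize}
For a fixed pattern $L$, the event that $a$ fits $L$ depends on $F_a$ alone. The next lemma shows that it is very unlikely.

\begin{lemma}\label{OneNode}
Let $D^2<M$, let $L$ be a $D$-pattern and let $a$ be a non-root node. Then
$$\Pr(a \text{ fits } L)\leq M^{-4|V_a|}.$$
\end{lemma}
\begin{proof}
Put $s=|V_a|$, so that $|V_{a^+}|=2s$. Condition (ii) does not involve $F_a$. Fix a triple $(A,f,g)$ which satisfies (ii) and has $|A|\geq s/2$. For $v\in V_{a^+}$, let $b_v$ be the number of vertices $u\in A$ with $g(v)\notin L_{f(u)}$. By (ii), every $u\in A$ is counted for at least $s$ vertices $v$, and so
$$\sum_{v\in V_{a^+}}b_v\geq |A|s\geq \frac{s^2}{2}.$$
Condition (i) holds only if, for every $v$, all $k$ choices of $v$ in $V_a$ avoid these $b_v$ vertices. This has probability
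$$\prod_{v\in V_{a^+}}\Big(1-\frac{b_v}{s}\Big)^{k}\leq \exp\Big(-\frac{k}{s}\sum_{v\in V_{a^+}}b_v\Big)\leq e^{-ks/2}=e^{-5hs}\leq M^{-7s},$$
where we used $e^5>2^7$. There are at most $(D+1)^s$ possibilities for $(A,f)$ and $(D^2+1)^{2s}$ possibilities for $g$. Since $D+1\leq D^2+1\leq M$, the number of triples is at most $M^{3s}$, and the lemma follows from the union bound.
\end{proof}

Define the {\it weight} of a pattern $L$ by
$$w(L)=\sum_{a \text{ fits } L}|V_a|.$$
The independence of the graphs $F_a$ allows us to bound the weights of all patterns at once.

\begin{lemma}\label{Weight}
With probability at least $1-4/M$, we have $w(L)<D^2$ for every positive integer $D$ with $D^2<M$ and every $D$-pattern $L$.
\end{lemma}
\begin{proof}
Fix $D$ and $L$. The events ``$a$ fits $L$'' are mutually independent, and there are fewer than $2M$ of them. By Lemma~\ref{OneNode},
$$\E\, M^{2w(L)}\leq \prod_{a}\big(1+M^{2|V_a|}M^{-4|V_a|}\big)\leq (1+M^{-2})^{2M}\leq e^{2/M}\leq 2,$$
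where the product is over the non-root nodes. Markov's inequality gives
$$\Pr\big(w(L)\geq D^2\big)\leq 2M^{-2D^2}.$$
By \eqref{Count}, there are at most $M^{D^2}$ choices of $L$ for each $D$. Hence the probability that the assertion fails is at most $\sum_{D\geq 1}2M^{-D^2}\leq 4/M$.
\end{proof}

We are now ready for the key result of the paper. Note that it places no restriction on the order of $\Gamma$, and that $\Gamma$ may depend on $F$.

\begin{theorem}\label{Hitting}
For every integer $h\geq 3$, there is a graph $F$ with $(h+1)2^h$ vertices, no isolated vertex and $\Delta(F)\leq 100h$ which has the following property. If $D$ is a positive integer and $\Gamma$ is a graph with $\Delta(\Gamma)\leq D$, then there is a set $X\subseteq V(\Gamma)$ which meets every copy of $F$ in $\Gamma$ and satisfies
$$|X|\leq \frac{D^2}{2^h}\,|V(\Gamma)|.$$
\end{theorem}
\begin{proof}
Since $5/M<1$, we may fix an outcome $F$ for which the conclusions of Lemmas~\ref{Degree} and~\ref{Weight} both hold. Let $D$ and $\Gamma$ be given. If $D^2\geq M$, we take $X=V(\Gamma)$. So assume that $D^2<M$. In particular, $D<M/2$.

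We associate a $D$-pattern $L^x$ with each vertex $x$ of $\Gamma$. List the neighbors of $x$ as $y^x_1,\ldots,y^x_r$, where $r\leq D$. The set
$$W_x=N_\Gamma(y^x_1)\cup\cdots\cup N_\Gamma(y^x_r)$$
has at most $D^2$ elements, so we may fix an injection $\iota_x:W_x\to[D^2]$. Put $L^x_i=\iota_x(N_\Gamma(y^x_i))$ for $i\leq r$, and $L^x_i=\emptyset$ for $r<i\leq D$.

For a leaf $b$ of $T$, let $P_b$ be the path in $T$ from $b$ to the root, and let
$$X_b=\{x\in V(\Gamma):\ \text{some non-root node of $P_b$ fits } L^x\}.$$

\noindent\textbf{Claim 1.} For each leaf $b$, the set $X_b$ meets every copy of $F$ in $\Gamma$.

\begin{proof}[Proof of the claim]
Take a copy of $F$ in $\Gamma$ and identify $F$ with it, so that every $V_a$ becomes a subset of $V(\Gamma)$. Call a node $a$ {\it dominated} if
$$|N_\Gamma(x)\cap V_a|\geq |V_a|/2\quad\text{for some } x\in V(F).$$
The leaf $b$ is dominated, because the only vertex of $V_b$ has a neighbor in $F$. The root is not dominated, because $D<M/2$. Hence $P_b$ contains a non-root node $a$ such that $a$ is dominated and $a^+$ is not.

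Choose $x\in V(F)$ such that the set $A=N_\Gamma(x)\cap V_a$ has at least $|V_a|/2$ elements. For $u\in A$, let $f(u)$ be the index $i$ with $u=y^x_i$. For $v\in V_{a^+}$, let $g(v)=\iota_x(v)$ if $v\in W_x$, and let $g(v)=0$ otherwise. As $\iota_x$ is injective and $N_\Gamma(u)\subseteq W_x$ for all $u\in A$, we have
\begin{equation}\label{Adjacent}
g(v)\in L^x_{f(u)}\iff uv\in E(\Gamma),\qquad\text{for all } u\in A \text{ and } v\in V_{a^+}.
\end{equation}
Every edge of $F_a$ is an edge of $\Gamma$, so \eqref{Adjacent} gives (i). Each $u\in A$ belongs to $V(F)$ and $a^+$ is not dominated, so $u$ is adjacent in $\Gamma$ to fewer than half of the vertices of $V_{a^+}$. Thus \eqref{Adjacent} also gives (ii). Therefore $a$ fits $L^x$, and $x\in X_b\cap V(F)$.
\end{proof}

A node $a$ lies on $P_b$ for exactly $|V_a|$ leaves $b$. Consequently, a vertex $x$ belongs to $X_b$ for at most $w(L^x)$ leaves $b$, and
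$$\sum_{b}|X_b|\leq \sum_{x\in V(\Gamma)}w(L^x)\leq D^2\,|V(\Gamma)|.$$
Since $T$ has $M$ leaves, one of them satisfies $|X_b|\leq D^2|V(\Gamma)|/M$. By Claim 1, the set $X=X_b$ is as required.
\end{proof}


\section{Degree reduction and lower bounds}
We now turn Theorem~\ref{Hitting} into lower bounds for size-Ramsey numbers. For a positive integer $\ell$, the {\it $\ell$-th power} $H^\ell$ of a graph $H$ is the graph on $V(H)$ in which two distinct vertices are adjacent if their distance in $H$ is at most $\ell$. Our first lemma shows that a graph has a large size-Ramsey number as soon as a small power of it contains $F$. The coloring in its proof is of the type used in \cite{RS,Ti}.

\begin{lemma}\label{Coloring}
Let $h\geq 3$, let $F$ be the graph given by Theorem~\ref{Hitting}, and let $H$ be a graph such that $H^\ell$ contains a copy of $F$. Then, for every graph $J$,
$$\hat R(H,J)\geq \frac14\,\tau(J)\,2^{h/(2\ell+1)}.$$
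\end{lemma}
\begin{proof}
Let $G$ be a graph with $m$ edges such that $G\longrightarrow(H,J)$. Put $d=2^{h/(2\ell+1)}$ and $d_0=\lfloor d\rfloor\geq 1$. Let $Y$ be the set of vertices of $G$ of degree greater than $d$, so that $|Y|\leq 2m/d$. Let $G'$ be the subgraph of $G$ induced on the vertices whose degree in $G$ is at least $1$ and at most $d$, and let $\Gamma=(G')^\ell$. Then $|V(\Gamma)|\leq 2m$ and, by the binomial theorem,
$$\Delta(\Gamma)\leq d_0\sum_{i=0}^{\ell-1}(d_0-1)^i\leq d_0^{\,\ell}.$$
Applying Theorem~\ref{Hitting} with $D=d_0^{\,\ell}$, we obtain a set $X$ which meets every copy of $F$ in $\Gamma$ and satisfies
$$|X|\leq \frac{d^{2\ell}}{2^h}\cdot 2m=\frac{2m}{d}.$$

Color an edge of $G$ blue if it has an end in $X\cup Y$, and red otherwise. All red edges lie in $G'-X$. Suppose that there is a red copy of $H$. Then $V(F)$ can be mapped injectively into $V(G)$ so that the ends of each edge of $F$ are joined by a red path of length at most $\ell$. As $F$ has no isolated vertex, this yields a copy of $F$ in $\Gamma$ which avoids $X$, a contradiction.

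Hence there is a blue copy of $J$. Every edge of this copy meets $X\cup Y$, and so $\tau(J)\leq |X|+|Y|\leq 4m/d$, as required.
\end{proof}

It remains to find a graph of small degree which has $F$ in a small power. For this we use the standard device of replacing vertices by trees.

\begin{lemma}\label{Trees}
Let $\Delta\geq 3$ and $t\geq 1$ be integers, and let $F$ be a graph with no isolated vertex and $\Delta(F)\leq(\Delta-1)^t$. Then there is a graph $H_0$ with $\Delta(H_0)\leq \Delta$ and at most $(1+t\Delta(F))|V(F)|$ vertices such that $H_0^{2t}$ contains $F$.
\end{lemma}
\begin{proof}
For each vertex $v$ of $F$, take a complete $(\Delta-1)$-ary tree of height $t$ with root $v$, these trees being pairwise disjoint. Assign distinct leaves of this tree to the edges of $F$ at $v$, and keep only the paths from $v$ to the assigned leaves. What is left is a tree $T_v$ with at most $1+t\Delta(F)$ vertices and maximum degree at most $\Delta$.

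For each edge $uv$ of $F$, identify the leaves of $T_u$ and $T_v$ assigned to $uv$, and call the resulting graph $H_0$. The identified vertices have degree two, and all other degrees are unchanged. The ends of each edge of $F$ are joined in $H_0$ by a path of length $2t$.
\end{proof}

For a positive integer $q$, let $S_q(H)$ be the graph obtained from $H$ by replacing its edges with internally disjoint paths of length $q$. In particular, $S_1(H)=H$. The two lemmas above give the following general form of Theorem~\ref{Basic}.

\begin{theorem}\label{General}
There is an absolute constant $n_0$ such that the following holds for all integers $n\geq n_0$ and $\Delta\geq 3$. Let
$$t=\left\lceil \frac{\log(100\log n)}{\log(\Delta-1)}\right\rceil.$$
Then there is a graph $H$ on $n$ vertices with $\Delta(H)\leq\Delta$ such that, for every integer $q\geq 1$ and every graph $J$,
\begin{equation}\label{OffDiagonal}
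\hat R(S_q(H),J)\geq \frac{\tau(J)}{4}\left(\frac{n}{\log^3 n}\right)^{1/(4qt+1)}
\end{equation}
and
\begin{equation}\label{Diagonal}
\hat R(S_q(H))\geq \frac{qn}{20}\left(\frac{n}{\log^3 n}\right)^{1/(4qt+1)}.
\end{equation}
\end{theorem}
\begin{proof}
Let $h=\lceil\log(n/\log^3 n)\rceil$. For large $n$ we have $3\leq h\leq\log n$ and
$$\frac{n}{\log^3 n}\leq 2^h\leq \frac{2n}{\log^3 n}.$$
Let $F$ be given by Theorem~\ref{Hitting}. Then $\Delta(F)\leq 100\log n\leq(\Delta-1)^t$, so Lemma~\ref{Trees} provides a graph $H_0$ with $\Delta(H_0)\leq\Delta$ and $F\subseteq H_0^{2t}$. Since $t\leq\lceil\log(100\log n)\rceil$ for every $\Delta\geq 3$,
$$|V(H_0)|\leq (1+100\,t\log n)(h+1)2^h=O\Big(\frac{n\log\log n}{\log n}\Big),$$
with an absolute implied constant. This is at most $n/2$ when $n_0$ is large enough. Let $H$ be the disjoint union of $H_0$ and a path on $n-|V(H_0)|$ vertices.

The $(2qt)$-th power of $S_q(H)$ contains $F$. Thus Lemma~\ref{Coloring}, applied with $\ell=2qt$, gives \eqref{OffDiagonal}. Moreover, $S_q(H)$ contains a path with at least $q(n/2-1)$ edges, and a vertex meets at most two of these edges. Hence $\tau(S_q(H))\geq q(n-2)/4\geq qn/5$, and \eqref{Diagonal} follows by taking $J=S_q(H)$ in \eqref{OffDiagonal}.
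\end{proof}

\begin{proof}[Proof of Theorem~\ref{Basic}]
Apply Theorem~\ref{General} with $\Delta=3$ and $q=1$. Here $t\leq\log\log n+8$, so
\begin{equation}\label{Cubic}
\left(\frac{n}{\log^3 n}\right)^{1/(4t+1)}\geq \left(\frac{n}{\log^3 n}\right)^{1/(4\log\log n+33)}=n^{\frac{1-o(1)}{4\log\log n}}.
\end{equation}
The bound on $\hat R(H)$ follows from \eqref{Diagonal}. The bound on $\hat R(H,C_n)$ follows from \eqref{OffDiagonal} and $\tau(C_n)\geq n/2$. In both cases the constant factor is absorbed by the $o(1)$ term.
\end{proof}

If the maximum degree is an arbitrarily small power of $\log n$, then $t$ is bounded and we obtain a lower bound of the form predicted by R\"odl and Szemer\'edi.

\begin{corollary}\label{Polynomial}
Let $0<\delta\leq 1$. For every sufficiently large $n$, there is a graph $H$ on $n$ vertices with $\Delta(H)\leq(\log n)^\delta$ and $\hat R(H)\geq n^{1+\delta/10}$.
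\end{corollary}
\begin{proof}
Apply Theorem~\ref{General} with $\Delta=\lfloor(\log n)^\delta\rfloor$ and $q=1$. The ratio in the definition of $t$ tends to $1/\delta$. So for large $n$ we have $t\leq\lfloor1/\delta\rfloor+1\leq 2/\delta$, and $4t+1\leq 9/\delta$. The assertion now follows from \eqref{Diagonal}.
\end{proof}

Our last application concerns subdivisions of an $n$-vertex graph $H$ of bounded degree. Dragani\'c, Krivelevich and Nenadov proved that $\hat R(S_q(H))=O(n^{1+1/q})$ for fixed $q$ \cite{DKN1}. Confirming a conjecture of Pak \cite{Pak}, they also proved that $\hat R(S_q(H))$ is linear in the order of $S_q(H)$ when $q\geq C\log n$, for a suitable constant $C$ \cite{DKN2}. Letzter, Pokrovskiy and Yepremyan \cite{LPY} raised the question of how close the first of these bounds is to the truth. We show that the term $1/q$ in the first result and the length $\log n$ in the second are both optimal up to a factor $O(\log\log n)$.

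\begin{corollary}\label{Subdivision}
For every sufficiently large $n$, there is a subcubic graph $H$ on $n$ vertices such that, for every integer $q\geq 1$,
$$\hat R(S_q(H))\geq \frac{1}{30}\,|V(S_q(H))|\;n^{1/(5q\log\log n)}.$$
In particular, $\hat R(S_q(H))/|V(S_q(H))|$ tends to infinity whenever $q=o(\log n/\log\log n)$.
\end{corollary}
\begin{proof}
Let $H$ be given by Theorem~\ref{General} with $\Delta=3$. As $H$ has at most $3n/2$ edges, $|V(S_q(H))|\leq 3qn/2$. Also $4qt+1\leq q(4t+1)$, and the right-hand side of \eqref{Cubic} is at least $n^{1/(5\log\log n)}$ for large $n$. Substituting these estimates in \eqref{Diagonal} gives the result.
\end{proof}

For even $q$, the graph $S_q(H)$ is bipartite and has girth at least $3q$. So a lower bound of the form $n^{1+c/\log\log n}$ also holds for some bipartite subcubic graphs whose girth exceeds any given constant, with $c$ depending on that constant.

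Finally, we point out where the factor $\log\log n$ comes from. The union bound in Lemma~\ref{OneNode} requires each vertex to make about $\log D$ random choices, and a subcubic tree with that many leaves has height about $\log\log D$. A doubly logarithmic term of a similar kind occurs in the work of Altschuler, Dodos, Tikhomirov and Tyros \cite{ADTT} on maps from a random regular graph to a fixed finite metric space.

\end{document}
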